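\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\B}{{\mathfrak B}}
\newcommand{\A}{{\mathfrak A}}
\newcommand{\Hi}{{\mathcal H}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Pb}{{\mathbf P}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Area law and half-chain factors\\ of uniformly clustering pure states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that summable decay of correlations implies the area law for pure
states on quantum spin chains, and that no weaker rate does. Exponential decay
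was required in the theorem of Brand\~ao and Horodecki. We also show that a
translation-invariant pure state generates a type I factor on the half-chain if
and only if it is uniformly clustering, at whatever rate. The entropy bound
holds for even pure states of the infinite fermion chain as well, where the
case of exponential decay was conjectured by Mazhar and Shapiro.
\end{abstract}

\section{Introduction}

A pure state on a quantum spin chain is said to obey the area law if the
entropies of its restrictions to intervals are bounded. The pure finitely
correlated states of Fannes, Nachtergaele and Werner \cite{FNW} have this
property, and Hastings \cite{H1} established it for gapped ground states.
Matsui \cite{M} showed that it forces the half-chain algebras to be factors of
type I.

Brand\~ao and Horodecki \cite{BH} derived the area law on finite chains from
exponential decay of correlations alone, with no Hamiltonian. Cho \cite{C} gave
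a simpler proof with a better constant. The difficulty is that highly entangled
systems may have very small correlation functions \cite{HLW,H2}. The
correlations found in \cite{BH,C} are exponentially small in an entropy, so that
they contradict only an exponential bound. To our knowledge, it has remained open
whether any slower decay is sufficient. Moreover, Mazhar and Shapiro
\cite[Appendix B]{MS} pointed out that the theorem does not directly apply to
pure states of the infinite fermion chain, and they stated its analogue there as
a conjecture. In the present paper we determine exactly which rates of decay
imply the area law, on finite and on infinite chains.

Our argument has an analogue in Ohno's proof \cite{O} that a strongly clustering
$C^*$-finitely correlated state is a factor state. There one has to control
observables which lie far away on \emph{both} sides of an interval. The
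generating triplet allows one to replace a region of arbitrary length by a window
of fixed length, and the finite dimension of this window makes the clustering
uniform. Our reduction to a window runs in the opposite direction. A general
state has no triplet, but a window can still screen off a long region
approximately, in the sense that a conditional mutual information is small. We
show that uniform clustering then bounds the entanglement of the whole region
by the size of the window.

In section 2, we define the coefficient $\eta_\phi(\ell)$ of uniform clustering
and show that it controls the width of the spectra of local density matrices. In
section 3, we construct correlations from small conditional mutual information.
Their size does not depend on any dimension, and this is the main new step. In
section 4, we prove that a pure state with $\eta_\phi\le\eta$, where
$\eta(\ell)\to0$, satisfies
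\[
S(J)\le {\rm const}(d,\eta)+24\sum_{\ell=1}^{|J|}\eta(\ell)
\]
for every interval $J$. Here $d$ is the dimension of one spin, the entropy is
taken to base $d$, and no translation invariance is assumed. In section 5, we
give equivalent conditions for the half-chain factor to be of type I. In section
6, we treat fermion chains and present examples which show that the order of the
above bound is optimal for every rate $\eta$.

\section{Spectra of local density matrices}

Let $d\ge2$ and $\B=\bigotimes_{\Z}M_d$. For $\Lambda\subset\Z$, the subalgebra
of the sites in $\Lambda$ is denoted by $\B_\Lambda$. Intervals are finite unless
the contrary is indicated. For an interval $A=[i,j]$ and
$\ell\in\N=\{1,2,\dots\}$, we put $A^\ell=[i-\ell,j+\ell]$.

\begin{definition}
For a state $\phi$ on $\B$, let
\[
\eta_\phi(\ell)=\sup|\phi(ac)-\phi(a)\phi(c)|,
\]
where the supremum is over all intervals $A$ and all contractions $a\in\B_A$ and
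$c\in\B_{\Z\setminus A^\ell}$. We call $\phi$ \emph{uniformly clustering} if
$\eta_\phi(\ell)\to0$ as $\ell\to\infty$.
\end{definition}

On a ring, this is the correlation between two arcs separated by $\ell$ sites,
which is assumed to decay exponentially in \cite{BH}. It matters that $c$ may
act on both sides of $A$. For the expander states of \cite{H2}, correlations
between two half-chains decay at a fixed exponential rate while the entropies
are arbitrarily large.

We write $\log$ for the logarithm to base $d$ and $\ln$ for the natural one. For
finite $\Lambda$, let $D_\Lambda$ be the density matrix of $\phi|\B_\Lambda$ and
$S(\Lambda)=-\Tr D_\Lambda\log D_\Lambda$. Unions of disjoint sets are written by
juxtaposition, and
\[
S(B|Y)=S(BY)-S(Y),\qquad I(X:B|Y)=S(B|Y)-S(B|XY).
\]
We use strong subadditivity \cite{LR} in the two forms
\begin{equation}\label{ssa}
S(B|XY)\le S(B|Y),\qquad S(B|X)+S(B|Y)\ge0 .
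\end{equation}

Let $h_\Lambda$ be the random variable which takes the value $-\log\lambda_k$
with probability $\lambda_k$, where the $\lambda_k$ are the nonzero eigenvalues
of $D_\Lambda$ counted with multiplicity. Its mean is $S(\Lambda)$. Its median is
denoted by
\[
m(\Lambda)=\min\{t \mid \Pb(h_\Lambda\le t)\ge1/2\}.
\]
Since there are at most $d^{|\Lambda|}$ eigenvalues, we have
\begin{equation}\label{trivial}
\Pb(h_\Lambda>|\Lambda|+t)\le d^{-t},\qquad 0\le m(\Lambda)\le|\Lambda|+1 .
\end{equation}

From now on, $\phi$ is a pure state with GNS representation $(\Hi,\pi,\Omega)$,
and $\eta$ is a function with $\eta_\phi\le\eta$. Let $A$ and $B$ be disjoint
finite sets and $C=\Z\setminus AB$. Since $\pi$ is irreducible, we can write
\begin{equation}\label{tensor}
\Hi=\Hi_A\otimes\Hi_B\otimes\Hi_C,\qquad \pi(\B_C)''=I\otimes I\otimes B(\Hi_C).
\end{equation}
If $A$ is an interval and $AB=A^\ell$, Kaplansky's density theorem shows that the
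bound $\eta(\ell)$ on correlations holds for all contractions on $\Hi_A$ and
$\Hi_C$. The reduced density operator $D_C$ of $\Omega$ has the same nonzero
eigenvalues as $D_{AB}$. We may therefore replace $\Hi_C$ by the range of $D_C$,
which is finite dimensional.

The spectral projections of $D_A$ and $D_C$ commute. Hence the vector $\Omega$
gives a joint distribution of $h_A=-\log D_A$ and $h_C=-\log D_C$, in which $h_C$
is distributed as $h_{AB}$. The first lemma is a standard rank estimate.

\begin{lemma}\label{joint}
For all real $s$ and $t$, both $\Pb(h_A\le s,\ h_C>t)$ and
$\Pb(h_C\le s,\ h_A>t)$ are at most $d^{|B|+s-t}$.
\end{lemma}
\begin{proof}
Let $P$ and $Q$ be the spectral projections for $h_A\le s$ and $h_C>t$. The rank
of $P\otimes I_B$ is at most $d^{s+|B|}$. The reduced operator of the vector
$Q\Omega$ on $\Hi_A\otimes\Hi_B$ has the same nonzero eigenvalues as $QD_C$, so
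its norm is at most $d^{-t}$. Thus $\|PQ\Omega\|^2\le d^{|B|+s-t}$. The other bound
follows by exchanging $A$ and $C$.
\end{proof}

The next lemma says that $h_A$ is concentrated near its median. For gapped ground
states, the width of this distribution was studied in \cite{AHS}. We put
\[
\delta(\ell)=4\eta(\ell)+8d^{-\ell},\qquad g(n)=56+24\sum_{\ell=1}^n\eta(\ell).
\]

\begin{lemma}\label{conc}
For every interval $A$ and every $\ell\in\N$, we have
\[
\Pb(|h_A-m(A)|>6\ell)\le\delta(\ell),\qquad S(A)\le m(A)+g(|A|).
\]
\end{lemma}
\begin{proof}
Let $B=A^\ell\setminus A$, so that $|B|=2\ell$. The bound on correlations,
applied to spectral projections, and Lemma \ref{joint} give
\begin{align*}
\Pb(h_A\le s)\,\Pb(h_C>s+3\ell)&\le\eta(\ell)+d^{-\ell},\\
\Pb(h_A>s+6\ell)&\le\Pb(h_C>s+3\ell)+d^{-\ell}.
\end{align*}
Consequently
\[
\Pb(h_A\le s)\,\Pb(h_A>s+6\ell)\le\delta(\ell)/4 .
\]
The first factor is at least $1/2$ for $s=m(A)$, and the second is at least $1/2$
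for every $s<m(A)-6\ell$. This proves the first assertion.

Let $n=|A|$. By (\ref{trivial}), we have $\E(h_A-n)_+\le1/\ln d\le2$. Hence
\[
S(A)\le2+m(A)+\int_0^n\Pb(h_A>m(A)+t)\,dt
\le m(A)+8+6\sum_{\ell=1}^n\delta(\ell),
\]
which is at most $m(A)+g(n)$.
\end{proof}

It remains to bound the median.

\section{Correlations and conditional mutual information}

In this section, $\Omega$ is any unit vector in a finite dimensional space
$\Hi_X\otimes\Hi_Y\otimes\Hi_B\otimes\Hi_C$, and
$\langle T\rangle=\langle\Omega,T\Omega\rangle$. Let $\rho$ and $\sigma$ be its
reduced density matrices on $\Hi_B\otimes\Hi_C$ and on $\Hi_C$. An operator $c$
on $\Hi_C$ is identified with $I_B\otimes c$ when it is multiplied by an operator
on $\Hi_B\otimes\Hi_C$. Complex powers and logarithms of positive matrices are
taken on the support and are zero on the kernel.

The system $Y$ plays the role of the window. The following proposition states
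that, if $Y$ screens $X$ from $B$ but is too small to carry the entanglement of
$XY$, then $XY$ is visibly correlated with $C$. Two known techniques enter the
proof. Complex interpolation was applied to conditional mutual information by
Wilde \cite{W} (see also \cite{SBT}). The truncation of a random sum of matrices
by means of its fourth moment comes from the noncommutative Grothendieck and
Khintchine inequalities \cite{Ha,HM}.

\begin{proposition}\label{key}
Let $\lambda,\mu>0$ and $W\ge1$. Let $P$ and $Q$ be the spectral projections of
$\rho$ for $[\lambda,W\lambda]$ and of $\sigma$ for $[\mu,W\mu]$. Assume that
\begin{enumerate}
\item[\rm(a)] $\Tr\rho P\ge1-1/800$ and $\Tr\sigma Q\ge1-1/800$,
\item[\rm(b)] $I(X:B|Y)\le1/(5\ln d)$,
\item[\rm(c)] $W\lambda\dim\Hi_Y\le1/400$.
\end{enumerate}
Then there are contractions $a$ on $\Hi_X\otimes\Hi_Y$ and $c$ on $\Hi_C$ such
that
\[
|\langle ac\rangle-\langle a\rangle\langle c\rangle|\ge\frac1{1800\,W}.
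\]
\end{proposition}
\begin{proof}
Write $\Omega=\sum_je_j\otimes\Omega_j$ with an orthonormal basis $\{e_j\}$ of
$\Hi_X$. Let $\rho_j$ and $\sigma_j$ be the unnormalized reduced operators of
$\Omega_j$ on $\Hi_B\otimes\Hi_C$ and on $\Hi_C$. Then
\[
\sum_j\rho_j=\rho,\qquad\sum_j\sigma_j=\sigma,\qquad
\operatorname{rank}\rho_j\le\dim\Hi_Y .
\]
The number
\[
I_0=\sum_j\Tr\rho_j(\ln\rho_j-\ln\rho-\ln\sigma_j+\ln\sigma)
\]
is the value of $I(X:B|C)\ln d$ after $X$ has been measured in the basis
$\{e_j\}$. By strong subadditivity, a measurement on $X$ does not increase
$I(X:B|C)$. Since $\Omega$ is a vector state, $I(X:B|C)=I(X:B|Y)$. Thus (b) gives
$I_0\le1/5$.

\emph{Step 1: interpolation.} The entire function
\[
f(z)=\sum_j\Tr\bigl(\rho_j^{1-2z}\rho^z\sigma^{-z}\sigma_j^{2z}\sigma^{-z}\rho^z\bigr)
\]
is bounded on the strip $0\le\operatorname{Re}z\le1/4$. For real $t$, we have
$|f(it)|\le\sum_j\Tr\rho_j=1$. The supports of $\rho$, $I_B\otimes\sigma$ and
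$I_B\otimes\sigma_j$ all contain that of $\rho_j$. Therefore $f(0)=1$ and
$f'(0)=-2I_0$. Put $M=\sup_t|f(1/4+it)|$. The three lines theorem gives
$|f(s)|\le M^{4s}$ for $0\le s\le1/4$, and by letting $s\to0$ we get
$M\ge e^{-I_0/2}>0.9$. We fix $z$ such that
\[
\operatorname{Re}z=1/4,\qquad|f(z)|\ge0.8 .
\]

For operators $F$ on $\Hi_B\otimes\Hi_C$ and $G$ on $\Hi_C$, define
\[
\beta(F,G)=\Tr(F\rho^z\sigma^{-z}G\sigma^{-z}\rho^z).
\]
We claim that
\begin{equation}\label{beta}
|\beta(F,G)|\le\|F\|_2\|G\|_2,
\end{equation}
where the Hilbert--Schmidt norm of $G$ is taken on $\Hi_C$. Put
$y=\sigma^{-z}G\sigma^{-z}$. By Lieb's theorem \cite{L}, the function
$T\mapsto\Tr(T^{1/2}y^*T^{1/2}y)$ is concave on the positive operators on
$\Hi_B\otimes\Hi_C$. It is invariant under conjugation by unitaries on $\Hi_B$,
and the average of these conjugates of $\rho$ is
$(\dim\Hi_B)^{-1}I_B\otimes\sigma$. Hence
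\[
\|\rho^zy\rho^z\|_2^2=\Tr(\rho^{1/2}y^*\rho^{1/2}y)
\le\Tr_{\Hi_C}(\sigma^{1/2}y^*\sigma^{1/2}y)\le\|G\|_2^2,
\]
and (\ref{beta}) follows from the Schwarz inequality.

\emph{Step 2: random sums.} Let $\omega_j$ be independent random variables,
uniformly distributed on the unit circle, and set
\[
F=\sum_j\bar\omega_j\rho_j^{1-2z},\qquad G=\sum_j\omega_j\sigma_j^{2z}.
\]
Both exponents have real part $1/2$, so
\[
\E F^*F=\E FF^*=\rho,\qquad\E G^*G=\E GG^*=\sigma,\qquad\E\beta(F,G)=f(z).
\]
We write $\tn{T}=(\E\|T\|_2^2)^{1/2}$ for a random matrix $T$. Then
$\tn F=\tn G=1$. For $F_1=PFP$, assumption (a) gives
\[
\tn{F-F_1}^2\le\tn{(I-P)F}^2+\tn{F(I-P)}^2=2\Tr\rho(I-P)\le0.05^2 .
\]
Put $Z_j=P\rho_j^{1-2z}P$. Both $\sum_jZ_j^*Z_j$ and $\sum_jZ_jZ_j^*$ are
dominated by $P\rho$, which has norm at most $W\lambda$ and trace at most $1$. The
mean of $\omega_i\bar\omega_j\omega_k\bar\omega_l$ vanishes unless $(i,k)=(j,l)$
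or $(i,k)=(l,j)$. Thus
\[
\E\Tr(F_1^*F_1)^2\le\Tr\Bigl(\sum_jZ_j^*Z_j\Bigr)^2+\Tr\Bigl(\sum_jZ_jZ_j^*\Bigr)^2
\le2W\lambda .
\]
Let $F_2$ be obtained from $F_1$ by replacing the singular values larger than
$30\sqrt{W\lambda}$ by zero. Then $F_2=PF_2P$, $\tn{F_2}\le1$ and
\[
\|F_2\|\le30\sqrt{W\lambda},\qquad
\tn{F_1-F_2}^2\le\frac{2W\lambda}{900\,W\lambda}<0.05^2 .
\]
In particular $\tn{F-F_2}\le0.1$. In the same way we obtain $G_2=QG_2Q$ with
$\tn{G_2}\le1$, $\|G_2\|\le30\sqrt{W\mu}$ and $\tn{G-G_2}\le0.1$. By (\ref{beta}),
\begin{equation}\label{big}
|\E\beta(F_2,G_2)|\ge0.8-0.1-0.1=0.6 .
\end{equation}

\emph{Step 3: the observables.} The operators
\[
x=\rho^{z-1/2}F_2\,\rho^{z-1/2},\qquad c=\sigma^{-z}G_2\,\sigma^{-z}
\]
have norm at most $30\sqrt W$. Take a Schmidt decomposition
$\Omega=\sum_k\sqrt{\lambda_k}\,u_k\otimes v_k$ between $XY$ and $BC$. Define $a$
on the span of the $u_k$ by $\langle u_k,au_l\rangle=\langle v_l,xv_k\rangle$, and
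extend it by zero. Then $\|a\|=\|x\|$, and for every operator $T$ on
$\Hi_B\otimes\Hi_C$ we have
\[
\langle aT\rangle=\Tr(\rho^{1/2}x\rho^{1/2}T)=\Tr(\rho^zF_2\rho^zT).
\]
Therefore
\[
\langle ac\rangle=\beta(F_2,G_2),\qquad\langle a\rangle=\Tr\rho^{2z}F_2,\qquad
|\langle c\rangle|=|\Tr\sigma^{1-2z}G_2|\le\|G_2\|_2 .
\]
The size of the window is used to estimate $\langle a\rangle$. Since
$\operatorname{rank}\rho_j\le\dim\Hi_Y$, assumption (c) yields
\begin{align*}
\E|\Tr\rho^{2z}F_1|^2&=\sum_j|\Tr P\rho^{2z}\rho_j^{1-2z}|^2
\le W\lambda\sum_j(\Tr\rho_j^{1/2})^2\\
&\le W\lambda\dim\Hi_Y\le0.05^2 .
\end{align*}
As $\|\rho^{2z}\|_2=1$, it follows that
$(\E|\langle a\rangle|^2)^{1/2}\le0.05+\tn{F_1-F_2}\le0.1$, and hence
$\E|\langle a\rangle\langle c\rangle|\le0.1$. Together with (\ref{big}), this
shows that $|\langle ac\rangle-\langle a\rangle\langle c\rangle|\ge1/2$ for some
choice of the $\omega_j$. Dividing $a$ and $c$ by $30\sqrt W$ completes the proof.
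\end{proof}

\section{Entropy of intervals}

We return to a pure state $\phi$ on $\B$ with $\eta_\phi\le\eta$, and we assume
that $\eta(\ell)\to0$. Choose first $p\in\N$ and then $L\in\N$ such that
\[
\delta(p)\le\frac1{800},\qquad\eta(L)<\frac{d^{-12p}}{1800},
\]
and put $\varepsilon=1/(5\ln d)$ and $K_0=6p+9$. These and all later constants
depend only on $d$ and $\eta$.

\begin{lemma}\label{window}
Let an interval $A$ be the disjoint union of sets $X$ and $Y$, and let
$B=A^L\setminus A$. If $I(X:B|Y)\le\varepsilon$, then $m(A)\le|Y|+K_0$.
\end{lemma}
\begin{proof}
We apply Proposition \ref{key} to the decomposition (\ref{tensor}). The operators
$\rho$ and $\sigma$ have the same nonzero eigenvalues as $D_A$ and $D_{A^L}$. By
Lemma \ref{conc} for the intervals $A$ and $A^L$, condition (a) holds with
\[
W=d^{12p},\qquad\lambda=d^{-m(A)-6p},\qquad\mu=d^{-m(A^L)-6p}.
\]
Condition (b) is assumed, and the conclusion of the proposition is excluded by
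the choice of $L$. So (c) fails, that is, $d^{6p-m(A)+|Y|}>1/400>d^{-9}$.
\end{proof}

Next we look for windows to which this lemma applies. An interval of length $L$
will be called a \emph{block}. For a block $B$, let $S_k^-(B)$ and $S_k^+(B)$ be
the conditional entropies of $B$ given the $k$ sites immediately to its left and
to its right, respectively, and put
\[
\kappa_k(B)=S_k^-(B)+S_k^+(B).
\]
By (\ref{ssa}), both $S_k^\pm(B)$ are nonincreasing in $k$, and
$0\le\kappa_k(B)\le2L$.

\begin{lemma}\label{cmi}
Let $A$ be an interval of length $n\ge2k$. Let $B_-$ and $B_+$ be the blocks
adjacent to it on the left and on the right, and let $B=B_-B_+$. Let $Y$ consist
of the first $k$ and the last $k$ sites of $A$, and let $X=A\setminus Y$. Then
\begin{align}
I(X:B|Y)&\le\sum_\pm\bigl(\kappa_k(B_\pm)-\kappa_{k'}(B_\pm)\bigr)
\quad\text{for all }k'\ge n+L,\label{cmi1}\\
I(X:B|Y)&\le\kappa_k(B_-)+\kappa_k(B_+).\label{cmi2}
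\end{align}
\end{lemma}
\begin{proof}
We have $I(X:B|Y)=S(B|Y)-S(B|A)$, and (\ref{ssa}) gives
\[
S(B|Y)=S(B_-|Y)+S(B_+|YB_-)\le S_k^+(B_-)+S_k^-(B_+).
\]
On the other hand,
\[
S(B|A)=S_n^+(B_-)+S_{n+L}^-(B_+)\ge S_{k'}^+(B_-)+S_{k'}^-(B_+).
\]
Since $S_k^\pm\ge S_{k'}^\pm$, this proves (\ref{cmi1}). Let $Z$ consist of the
$k$ sites to the left of $B_-$ and the $k$ sites to the right of $B_+$. By
(\ref{ssa}) again,
\[
-S(B|A)\le S(B|Z)\le S_k^-(B_-)+S_k^+(B_+),
\]
and (\ref{cmi2}) follows.
\end{proof}

The proof of the following lemma uses a pigeonhole argument over length scales,
as in \cite{H1,BH}. Here it is applied to conditional entropies of blocks whose
length stays fixed.

\begin{lemma}\label{good}
There is $N\in\N$, depending only on $d$ and $\eta$, such that every interval of
length $N$ contains a block $B$ with $\kappa_N(B)\le\varepsilon/2$.
\end{lemma}
\begin{proof}
Put $\theta=\varepsilon/(4L)$, $q=\lceil4/\theta\rceil$ and
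$T=\lceil12L/\varepsilon\rceil$. Since $g(n)/n\to0$, there is a positive multiple
$k_0$ of $L$ such that $K_0+g(n)\le\theta n/2$ for all $n\ge k_0$. Define
\[
k_r=(q+1)^rk_0,\qquad n_r=qk_r,\qquad N=2k_T .
\]
Note that $2k_r\le n_r$ and $n_r+L\le k_{r+1}$. The hypothesis on $\phi$ is
preserved by translations, so it suffices to consider the interval $[1,N]$.

Call $r$ \emph{bad} for a block $B$ if
$\kappa_{k_r}(B)-\kappa_{k_{r+1}}(B)>\varepsilon/2$. For each block, fewer than
$4L/\varepsilon$ values of $r$ are bad. Consider the intervals
\[
A_{i,r}=[i+1,i+n_r]\subset[1,N],\qquad0\le i<k_T,\quad0\le r<T .
\]
Altogether they have $k_T$ different left adjacent blocks and at most $2k_T$
different right adjacent blocks. For fixed $r$, the block on a given side
determines $i$. Hence the number of pairs $(i,r)$ such that $r$ is bad for a
block adjacent to $A_{i,r}$ is less than $3k_T\cdot4L/\varepsilon\le k_TT$. We can
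therefore choose $A=A_{i,r}$ such that $r$ is bad for neither adjacent block.

By (\ref{cmi1}) and Lemma \ref{window}, we have $m(A)\le2k_r+K_0$. Lemma
\ref{conc} then gives
\[
S(A)\le2k_r+K_0+g(n_r)\le\theta n_r .
\]
Divide $A$ into consecutive blocks $B_1,\dots,B_v$, where $v=n_r/L$. By
(\ref{ssa}) and the chain rule,
\[
\sum_{j=1}^v\kappa_N(B_j)\le\sum_{j=1}^v
\bigl(S(B_j|B_1\cdots B_{j-1})+S(B_j|B_{j+1}\cdots B_v)\bigr)=2S(A).
\]
The right side is at most $v\varepsilon/2$, so one of the $B_j$ is as required.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\eta:\N\to[0,\infty)$ tend to zero. There is a constant $K$, depending only
on $d$ and $\eta$, such that the following hold for every pure state $\phi$ on
$\B$ with $\eta_\phi\le\eta$ and every interval $J$.
\begin{enumerate}
\item[\rm(i)] $m(J)\le K$. In particular, $\|D_J\|\ge d^{-K}$.
\item[\rm(ii)] For each $\ell\in\N$, there is a projection $P\in\B_J$ of rank at
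most $d^{K+6\ell}$ with $\phi(P)\ge1-4\eta(\ell)-8d^{-\ell}$.
\item[\rm(iii)] $S(J)\le K+56+24\sum_{\ell=1}^{|J|}\eta(\ell)$.
\end{enumerate}
Consequently, a pure state with $\sum_\ell\eta_\phi(\ell)<\infty$ obeys the area
law.
\end{theorem}
\begin{proof}
Put $K=4N+2K_0$. By Lemma \ref{conc}, it is enough to prove (i); in (ii) one then
takes the spectral projection for $h_J\le K+6\ell$. If $|J|\le4N$, (i) follows
from (\ref{trivial}).

Let $|J|>4N$. By Lemma \ref{good}, there are a block $B_-$ within the first $N$
sites of $J$ and a block $B_+$ within the last $N$ sites such that
$\kappa_N(B_\pm)\le\varepsilon/2$. The interval $A$ between them has length at
least $2N$. By (\ref{cmi2}) with $k=N$ and Lemma \ref{window}, we obtain
\[
m(A)\le2N+K_0,
\]
however long $A$ is. Since $|J\setminus A|\le2N$, Lemma \ref{joint} with
$B=J\setminus A$ gives
\[
\Pb(h_J\le m(A)+2N+2)\ge1/2-d^{-2}\ge1/4 .
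\]
But $\Pb(h_J<m(J)-6p)\le\delta(p)<1/4$. Hence $m(J)\le m(A)+2N+2+6p\le K$.
\end{proof}

The theorem covers finite chains, since a vector state of a finite chain can be
extended by a pure product state without increasing $\eta_\phi$. It also holds on
a ring, with arcs in place of intervals. Indeed, complementary arcs have the same
nonzero spectrum, so we may take $J$ to be the shorter one. If $|J|>4N$, the ring
has more than $8N$ sites, and none of the sets in Lemmas \ref{cmi} and \ref{good}
wraps around. The proof of Lemma \ref{conc} remains valid when $C$ is empty.

The gain over \cite{BH,C} is in the hypothesis and not in the constant. For
$\eta(\ell)=e^{-\ell/\xi}$ and fixed $d$, our choices give
$K=\exp O(\xi^2\ln\xi)$ as $\xi\to\infty$, which is larger than the bounds
obtained there.

\section{Equivalent conditions for type I factor}

We first show that a uniformly clustering pure state clusters in norm. We write
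$\phi_\Lambda=\phi|\B_\Lambda$.

\begin{corollary}\label{norm}
If $\phi$ is pure and uniformly clustering, then
\begin{equation}\label{normeq}
\lim_{\ell\to\infty}\sup_A\|\phi_{AC}-\phi_A\otimes\phi_C\|=0,
\end{equation}
where $A$ runs over the intervals and $C=\Z\setminus A^\ell$.
\end{corollary}
\begin{proof}
Let $\eta=\eta_\phi$ and $k\in\N$. Take a projection $P\in\B_A$ of rank at most
$d^{K+6k}$ with $\phi(P)\ge1-\delta(k)$. For a contraction $T\in\B_{AC}$, replacing
$T$ by $PTP$ changes its value in either of the two states by at most
$2\delta(k)^{1/2}$. We can write $PTP=\sum e_{ij}c_{ij}$ with matrix units
$e_{ij}$ of $P\B_AP$ and contractions $c_{ij}\in\B_C$. Thus
\[
\|\phi_{AC}-\phi_A\otimes\phi_C\|\le4\delta(k)^{1/2}+d^{2K+12k}\eta(\ell).
\]
Now let $\ell\to\infty$ and then $k\to\infty$.
\end{proof}

Put $\B_-=\B_{(-\infty,0]}$ and $\B_+=\B_{[1,\infty)}$. For a pure state, the
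algebras $\pi(\B_\pm)''$ are factors, because their centers commute with
$\pi(\B)$. Condition (i) below is known as the split property. The new
implication in the next theorem is (ii) $\Rightarrow$ (iv), together with its
consequence (iii). The implication (iv) $\Rightarrow$ (i) is a variant of
Matsui's theorem \cite{M}.

\begin{theorem}\label{equiv}
For a translation-invariant pure state $\phi$ on $\B$, the following conditions
are equivalent.
\begin{enumerate}
\item[\rm(i)] $\pi(\B_+)''$ is a factor of type ${\rm I}$.
\item[\rm(ii)] $\phi$ is uniformly clustering.
\item[\rm(iii)] $\phi$ satisfies {\rm(\ref{normeq})}.
\item[\rm(iv)] $\inf_n\|D_{[1,n]}\|>0$.
\end{enumerate}
The implications {\rm(iii)} $\Leftrightarrow$ {\rm(ii)} $\Rightarrow$ {\rm(iv)}
$\Rightarrow$ {\rm(i)} hold without translation invariance.
\end{theorem}
\begin{proof}
(iii) $\Rightarrow$ (ii) is clear, (ii) $\Rightarrow$ (iii) is Corollary
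\ref{norm}, and (ii) $\Rightarrow$ (iv) is Theorem \ref{main} (i).

(iv) $\Rightarrow$ (i). Let $t>0$ be the infimum. The largest term in the Schmidt
decomposition of $\Omega$ between $[1,n]$ and its complement gives a unit product
vector $\Phi_n$ with $|\langle\Phi_n,\Omega\rangle|^2\ge t$. Its vector state is
within $2\sqrt{1-t}$ of $\phi$. A weak* limit point $\psi$ of these states has the
form $\psi_-\otimes\psi_+$ on $\B_-\otimes\B_+$ and satisfies $\|\psi-\phi\|<2$. So
$\psi$ and $\phi$ are not disjoint, and the irreducible representation $\pi$ is
contained in $\pi_{\psi_-}\otimes\pi_{\psi_+}$.

Put ${\mathcal M}_\pm=\pi_{\psi_\pm}(\B_\pm)''$. We obtain a normal homomorphism
$\Psi$ from ${\mathcal M}_-\bar\otimes{\mathcal M}_+$ onto $B(\Hi)$ which extends
$\pi$. Let $z_\pm$ be the central support of $\Psi|{\mathcal M}_\pm$. Then
$z_\pm{\mathcal M}_\pm\cong\pi(\B_\pm)''$ are factors and $\Psi(z_-\otimes z_+)=I$.
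Hence $\Psi$ is an isomorphism from the factor
$z_-{\mathcal M}_-\bar\otimes z_+{\mathcal M}_+$ onto $B(\Hi)$. A tensor product of
two factors is of type I only if both are \cite[Chapter V]{T}.

(i) $\Rightarrow$ (ii). Write $\Hi=\Hi_-\otimes\Hi_+$ with
$\pi(\B_+)''=I\otimes B(\Hi_+)$, and take a unit product vector $\Phi$. Let
$\gamma>0$. By Kadison's transitivity theorem and the norm density of local
unitaries, there are $k\in\N$ and a unitary $U\in\B_{[1-k,k]}$ with
$\|\pi(U)\Omega-\Phi\|\le\gamma$. Thus $\phi(U^*\cdot U)$ is within $2\gamma$ of a
state which is a product across the middle of $[1-k,k]$.

Let $\ell\ge2k$ and let $A$ be an interval. Place a translate of $U$ in each of
the two components of $A^\ell\setminus A$, and let $V$ be the product of these
translates. Their midpoints cut $\Z$ into three parts
$\Lambda_-,\Lambda_0,\Lambda_+$. The state $\psi=\phi(V^*\cdot V)$ is within
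$2\gamma$ of a product across each of the two cuts, since the other unitary acts
on only one side of that cut. It is therefore within $6\gamma$ of the product of
its own restrictions to the two sides. Using both cuts, we get
\[
\|\psi-\psi_{\Lambda_-}\otimes\psi_{\Lambda_0}\otimes\psi_{\Lambda_+}\|\le12\gamma .
\]
On $\B_{AC}$ with $C=\Z\setminus A^\ell$, the states $\psi$ and $\phi$ agree.
Hence $\eta_\phi(\ell)\le36\gamma$.
\end{proof}

Thus a half-chain factor of type II or III is always detected by correlation
functions: $\eta_\phi(\ell)$ stays above a positive constant at all distances.

\section{Fermion chains and examples}

Let $\A$ be the CAR algebra over $\Z$ with $\nu$ modes at each site, and put
$d=2^\nu$. For finite $\Lambda$, the algebra $\A_\Lambda$ is a full matrix algebra
of size $d^{|\Lambda|}$, so $D_\Lambda$, $S(\Lambda)$ and $m(\Lambda)$ are defined
as before. We define $\eta_\phi$ with $\A$ in place of $\B$. We write $a=a_e+a_o$
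for the decomposition into even and odd parts. A state is even if it vanishes on
odd elements.

\begin{theorem}\label{car}
Let $\phi$ be an even pure state on $\A$ with $2\eta_\phi\le\eta$, where
$\eta(\ell)\to0$. Then the conclusions of Theorem \ref{main} hold for $\phi$. In
particular, $\sum_\ell\eta_\phi(\ell)<\infty$ implies $\sup_JS(J)<\infty$.
\end{theorem}
\begin{proof}
Let $\Gamma_\Lambda\in\A_\Lambda$ be the parity operator of a finite set
$\Lambda$. Give $\Lambda$ any total order, which need not be that of $\Z$. The
Jordan--Wigner transformation for this order identifies $\A_\Lambda$ with
$\bigotimes_\Lambda M_d$. If $\Lambda_1$ is a segment in this order and
$\Lambda_0$ is the set of sites preceding it, then
$a\mapsto a_e+a_o\Gamma_{\Lambda_0}$ is an isomorphism from $\A_{\Lambda_1}$ onto
$\bigotimes_{\Lambda_1}M_d$. It preserves $\phi$, since $\phi$ is even. So the
density matrix of a segment has the same spectrum in both descriptions. The order
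$X,Y,B$ now proves the first inequality of (\ref{ssa}) for $\A$, and the order
$X,B,Y$ proves the second.

Apart from (\ref{ssa}), the tensor product structure was used only through
(\ref{tensor}). For Lemmas \ref{joint} and \ref{conc}, we order $\Lambda=AB$ as
$A,B$. For Lemma \ref{window}, we order it as $X,Y,B$. The sets whose spectra
occur there are $A=XY$, $AB$, $Y$ and $YB$, and all of them are segments. In each
case we write $\Hi=\Hi_\Lambda\otimes\Hi_C$ with $B(\Hi_C)=\pi(\A_\Lambda)'$.
Since $A$ is an initial segment, its tensor factor is $\A_A$ itself. It remains
to check, for $\Lambda=A^\ell$, that correlations between contractions in $\A_A$
and in $B(\Hi_C)$ are at most $2\eta_\phi(\ell)$.

We have $\A=\A_\Lambda\otimes{\mathfrak N}$ with
${\mathfrak N}=\{c_e+c_o\Gamma_\Lambda\mid c\in\A_C\}$, and hence
$B(\Hi_C)=\pi({\mathfrak N})''$. Let $\Gamma$ be the unitary which implements the
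parity automorphism and fixes $\Omega$. The unitary
$\Gamma_C=\pi(\Gamma_\Lambda)\Gamma$ commutes with $\pi(\A_\Lambda)$ and with
$\Gamma$. It is therefore a weak limit of even elements of $\pi({\mathfrak N})$,
and so belongs to $\pi(\A_C)''$. For a contraction
$c'=c_e+c_o\Gamma_\Lambda$ in ${\mathfrak N}$, we have
\[
\pi(c')\Omega=c''\Omega,\qquad c''=\pi(c_e)+\pi(c_o)\Gamma_C\in\pi(\A_C)'',\qquad
\|c''\|\le2 .
\]
By Kaplansky's density theorem for $\pi(\A_C)$, we get
$|\phi(ac')-\phi(a)\phi(c')|\le2\eta_\phi(\ell)$ for every contraction $a\in\A_A$.
The same theorem for $\pi({\mathfrak N})$ extends this bound to all contractions
in $B(\Hi_C)$.
\end{proof}

The condition considered in \cite[Appendix B]{MS} is that the correlations
between contractions in $\A_X$ and $\A_Y$ are at most
$2^{-\operatorname{dist}(X,Y)/\xi}$ whenever $\operatorname{dist}(X,Y)\ge l_0$,
with constants independent of the sets $X$ and $Y$. It gives
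$\eta_\phi(\ell)\le2^{-\ell/\xi}$ for $\ell\ge l_0$. Theorem \ref{car} therefore
proves the conjectured infinite-volume fermionic form of the
Brand\~ao--Horodecki theorem for all even pure states.

Finally, we show that Theorem \ref{main} (iii) has the correct order for every
rate of decay.

\begin{example}
Let $d=3$, and let $\eta:\N\to[0,1]$ be nonincreasing and tend to zero. We
construct a pure state with $\eta_\phi\le\eta$ and
\begin{equation}\label{lower}
S([1,n])\ge\frac{\log2}{12}\Bigl(\sum_{\ell=1}^n\eta(\ell)-1\Bigr)
\qquad(n\in\N).
\end{equation}
The algebra $\B$ acts irreducibly on the Hilbert space whose orthonormal basis
consists of the sequences in $\{0,1,2\}^\Z$ with finitely many nonzero entries.
For $k\ge0$, let
\[
\Phi_k=2^{-k/2}\sum_{u\in\{1,2\}^k}
|\cdots0\,u_k\cdots u_1\,u_1\cdots u_k\,0\cdots\rangle,
\]
where the nonzero entries occupy $[1-k,k]$. Define probabilities $p_k$, $k\ge0$,
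by $\sum_{k\ge j}p_k=\eta(2j)/6$ for $j\ge1$. Let $\phi$ be the vector state of
$\Omega=\sum_k\sqrt{p_k}\,\Phi_k$.

The left half of each sequence determines the right half, so $D_{[1,n]}$ is
diagonal. Given $k$, the first $\min(k,n)$ letters are uniformly distributed on
$\{1,2\}$. Hence
\[
S([1,n])\ge\log2\sum_kp_k\min(k,n)=\frac{\log2}6\sum_{j=1}^n\eta(2j),
\]
and (\ref{lower}) follows from the monotonicity of $\eta$.

To estimate the correlations, put $r(x)=x$ for $x\ge1$ and $r(x)=1-x$ for
$x\le0$. The entry of $\Phi_k$ at $x$ is zero exactly when $k<r(x)$. Let $A$ be an
interval and $C=\Z\setminus A^\ell$. Let $\Lambda$ be one of $A$ and $C$ on which
the minimum of $r$ is the larger, and call this minimum $j+1$. Since
$|x-y|\le r(x)+r(y)-1$ and $\operatorname{dist}(A,C)=\ell+1$, we have $2j\ge\ell$.
A site of $\Lambda$ attaining the minimum has a neighbor $b$ with $r(b)=j$, and
$b$ lies in neither $A$ nor $C$.

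The projection onto the letter $0$ at $b$ commutes with $\B_{AC}$. It maps
$\Omega$ to $\sum_{k<j}\sqrt{p_k}\,\Phi_k$, in which all entries on $\Lambda$ are
zero. Therefore $\phi_{AC}=(1-t)\psi_0+t\psi_1$ for states $\psi_0$ and $\psi_1$,
where $t=\eta(2j)/6$ and $\psi_0$ is a product state on $\B_A\otimes\B_C$. Thus
$\|\phi_{AC}-\psi_0\|\le2t$, and the correlation between contractions is at most
$6t\le\eta(\ell)$.

In particular, for $d\ge3$, a nonincreasing rate $\eta(\ell)\to0$ forces the area
law for all pure states with $\eta_\phi\le\eta$ if and only if
$\sum_\ell\eta(\ell)<\infty$. For $\eta(\ell)=\ell^{-\alpha}$, the largest
possible entropy of $n$ consecutive sites is bounded if $\alpha>1$, of order
$\ln n$ if $\alpha=1$, and of order $n^{1-\alpha}$ if $0<\alpha<1$.
\end{example}

\end{document}
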